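\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\simq}{\sim_{\mathbb{Q}}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Boundedness and holomorphic sectional curvature]
{On the boundedness of non-collapsed K\"ahler manifolds
with positive holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32Q10, Secondary 53C55, 14E30, 14M22.}
\keywords{Holomorphic sectional curvature, finiteness theorems,
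bounded families, rational curves, generalized pairs.}

\begin{abstract}
We prove a finiteness theorem for compact K\"ahler manifolds of fixed dimension
whose holomorphic sectional curvature is at least $2$.
Those with volume bounded below are birationally bounded.
If the areas of rational curves are also bounded below,
then they form a bounded family, and so they have finitely many
deformation types and diffeomorphism types.
No other curvature bound and no integrality of the K\"ahler class is assumed.
The proof applies Royden's lemma to the horizontal directions of rational fibrations,
and uses the resulting inequality to control a tower of Fano type fibrations.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-1}

A compact K\"ahler manifold with positive Ricci curvature is a Fano manifold,
and two fundamental theorems apply to it (see \cite{Cam92}, \cite{KMM92}):
Fano manifolds are rationally connected,
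and they form a bounded family in each dimension.

Yau asked in \cite{Yau82} for the counterpart of the first theorem
for positive holomorphic sectional curvature.
It was obtained by Heier--Wong \cite{HW20} in the projective case
and by Yang \cite{Yan18} in general.
The literal counterpart of the second theorem is false.
Hitchin \cite{Hit75} constructed K\"ahler metrics with positive holomorphic
sectional curvature on all Hirzebruch surfaces,
and Zhang \cite{Zha26} recently did so on all rational surfaces.

Let us scale such a metric $\omega$ so that its holomorphic sectional curvature
satisfies $H_\omega\geq 2$. Much is now known about the size of the manifold.
There are sharp estimates for the diameter \cite{Tsu57},
the volume \cite{DS26}, the volume of balls \cite{GZ26},
and the first eigenvalue \cite{FWY26}.
In Riemannian geometry, estimates of this kind are followed by finiteness theorems
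for non-collapsed manifolds (see \cite{Che70}, \cite{GPW90}).
These theorems are not available here,
because $H_\omega\geq2$ gives no lower bound for the sectional curvature,
nor even for the Ricci curvature.
The finiteness results that we know of need further assumptions:
two-sided curvature bounds as in \cite{Che70},
pointwise pinching on surfaces as in \cite{Wan26},
or an integral K\"ahler class, for which Matsusaka's theory applies.
This leaves the following problem.

\begin{prob}\label{prob}
Do the non-collapsed compact K\"ahler manifolds of dimension $n$
with $H_\omega\geq2$ form a bounded family?
\end{prob}

We have not seen the problem recorded in this form,
and the word ``non-collapsed'' has to be given a meaning.
A K\"ahler manifold can degenerate by losing its volume,
or by shrinking rational curves as in a small blow-up.
Our main result answers Problem \ref{prob} affirmatively
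when these two degenerations are excluded.
Excluding the first one is enough for the birational version.

\begin{theo}\label{main-thm}
For every positive integer $n$ and every $a>0$, there is a constant $C(n,a)$
with the following property.
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ such that
$$
H_\omega\geq 2 \quad\text{and}\quad \int_X\omega^n\geq a.
$$
\begin{enumerate}
\item $X$ is birational to a subvariety of a projective space
of degree at most $C(n,a)$.
\item If moreover $\int_\Sigma\omega\geq a$ for every rational curve $\Sigma\subset X$,
then $X$ itself embeds in a projective space with degree at most $C(n,a)$.
\end{enumerate}
\end{theo}

\begin{cor}\label{main-cor}
Fix $n$ and $a>0$.
There are only finitely many deformation types, and hence diffeomorphism types,
of compact K\"ahler manifolds of dimension $n$ with $H_\omega\geq2$
that satisfy one of the following conditions\,$:$
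\begin{itemize}
\item The volume and the areas of all rational curves are at least $a$.
\item The injectivity radius is at least $a$.
\end{itemize}
\end{cor}

\begin{rem}
Hitchin's examples show that the two lower bounds in Theorem \ref{main-thm} (2)
cannot both be removed.
We do not know whether one of them alone is sufficient for (2).
Our constants are not effective.
\end{rem}

The difficulty is that $[\omega]$ is a real class and $-K_X$ need not be big.
We therefore have to construct an \emph{integral} divisor comparable to $[\omega]$.
The minimal model program decomposes $X$ birationally into a tower of
Fano type fibrations, and we build the divisor from the anticanonical divisors
of its stages. This works provided that the pseudo-effective threshold at each stage
is bounded away from zero.

That bound comes from the idea of Matsumura's paper \cite{Mat20}.
Given a dominant map $f:X\dashrightarrow Y$,
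he applied Royden's lemma only to the orthogonal complement of the fibers,
and deduced from $H_\omega\geq0$ that $K_Y$ is not big.
For us the essential feature is that this argument is uniform in $f$.
When $H_\omega\geq2$, it shows that the $\omega$-degree of $f^*K_Y$ is negative
by a definite amount, however complicated $f$ is (Lemma \ref{horizontal}).
We use it in integrated form;
integral arguments of this type appear in \cite{HW20} and \cite{ZZ25}.
On the algebraic side we rely on \cite{BCHM} and on two theorems of Birkar,
from \cite{Bir21} and from the preprint \cite{Bir23}.
Towers of Fano fibrations were used for other boundedness problems
in \cite{BDS24} and \cite{Bir23}.

Section \ref{Sec-2} contains the two curvature estimates
and the algebraic results that we quote.
Theorem \ref{main-thm} and Corollary \ref{main-cor} are proved in Section \ref{Sec-3}.

All manifolds are connected, all varieties are normal and projective over $\mathbb{C}$
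unless otherwise stated, and divisors have rational coefficients.
We use one symbol for a $\Q$-Cartier divisor and for its pull-backs by morphisms.
We write $D\preceq D'$ if $D'-D$ is pseudo-effective on a common model.
A \emph{contraction} is a surjective morphism with connected fibers.

\section{Preliminaries}\label{Sec-2}

\subsection{Curvature estimates}
We write $\omega=\sqrt{-1}\,g_{i\bar j}\,dz^i\wedge d\bar z^j$,
and we denote by $R_{i\bar jk\bar l}$ and $R_{i\bar j}$
the curvature tensor and the Ricci tensor.
The holomorphic sectional curvature
$H_\omega(v)=R(v,\bar v,v,\bar v)/|v|^4$ is the sectional curvature of
the line $\mathbb{C}v$ for the Riemannian metric $2\operatorname{Re}g$.

Let $e_1,\dots,e_m$ be orthonormal tangent vectors.
By Royden's lemma \cite{Roy80},
$2\sum_{i,j} R(e_i,\bar e_i,e_j,\bar e_j)$ equals $\sum_i H_\omega(e_i)$ plus
the mean of $R(\eta,\bar\eta,\eta,\bar\eta)$ over the vectors
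$\eta=\sum\zeta_ie_i$ with $\zeta_i^4=1$.
Hence $H_\omega\geq\kappa$ implies
\begin{equation}\label{royden}
\sum_{i,j=1}^m R(e_i,\bar e_i,e_j,\bar e_j)\geq \kappa\,\frac{m(m+1)}{2}.
\end{equation}

In the next two lemmas, $X$ is a smooth variety of dimension $n$,
$L$ is an ample divisor, and $\omega\in 2\pi c_1(L)$ is a K\"ahler metric
with $H_\omega\geq\kappa>0$.

\begin{lemm}\label{horizontal}
Let $f:X\dashrightarrow Y$ be a dominant rational map
to a smooth variety of dimension $m\geq1$. Then
$$
f^*K_Y\cdot L^{n-1}\leq-\kappa\,\frac{m(m+1)}{2n}\,L^n.
$$
\end{lemm}

\begin{proof}
Let $B$ be a smooth hermitian endomorphism of $T_X$.
In a unitary frame, summing over repeated indices, the Ricci identity reads
$$
\nabla_{\bar i}\nabla_kB_{i\bar j}-\nabla_k\nabla_{\bar i}B_{i\bar j}
=R_{k\bar q}B_{q\bar j}-R_{k\bar jp\bar i}B_{i\bar p}.
$$
We multiply by $B_{j\bar k}$ and integrate by parts.
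The left hand side becomes the integral of
$\sum_j|\nabla_{\bar i}B_{i\bar j}|^2
-\nabla_kB_{i\bar j}\,\overline{\nabla_iB_{k\bar j}}$.
By the Cauchy--Schwarz inequality, this function is at least $-|\nabla'B|^2$,
where $|\nabla'B|^2=\sum|\nabla_kB_{i\bar j}|^2$. Thus
\begin{equation}\label{bochner}
\int_X\big(R_{k\bar q}B_{q\bar j}B_{j\bar k}+|\nabla'B|^2\big)\,\omega^n
\geq\int_XR_{k\bar jp\bar i}B_{j\bar k}B_{i\bar p}\,\omega^n.
\end{equation}
By density, this holds for every hermitian $B$ of Sobolev class $W^{1,2}$.

Let $V\subset T_X$ be the saturated subsheaf given by the kernel of $df$,
and put $Q=T_X/V$.
The orthogonal projection $P$ onto $V^\perp$ is smooth outside
an analytic set of codimension at least two.
By the Chern--Weil formula for saturated subsheaves
(see \cite{UY86}, \cite[Lemma 3.2]{Sim88}), it is of class $W^{1,2}$ and
$$
2\pi n\,c_1(Q)\cdot[\omega]^{n-1}
=\int_X\big(R_{k\bar q}P_{q\bar k}+|\nabla'P|^2\big)\,\omega^n.
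$$
As $P^2=P$, this is the left hand side of (\ref{bochner}) for $B=P$.
The integrand on the right hand side of (\ref{bochner}) is the sum
in (\ref{royden}) for an orthonormal basis of $V^\perp$. Therefore
$$
n\,c_1(Q)\cdot L^{n-1}\geq\kappa\,\frac{m(m+1)}{2}\,L^n.
$$
Outside the indeterminacy locus, $df:Q\to f^*T_Y$ is generically an isomorphism.
So $-f^*K_Y-c_1(Q)$ is effective, and the lemma follows.
\end{proof}

The second estimate is a form of Liu's three circle argument \cite{Liu16}.
We include a proof and make no attempt to get the best constant.

\begin{lemm}\label{lelong}
Every effective divisor $D\simq L$ satisfies
$\mult_pD\leq\pi^2/(2\kappa)$ at every point $p\in X$.
\end{lemm}

\begin{proof}
The diameter of $X$ is at most $\pi/\sqrt\kappa$ by \cite{Tsu57}.
Fix $\delta>\pi/\sqrt\kappa$.
The function $U(s)=\log s-s/\delta^2$ is increasing on $(0,\delta^2)$.
Let $\sigma$ be a section of $jL$ with divisor $jD$,
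and put $\varphi=j^{-1}\log|\sigma|^2$, using a metric with curvature $j\omega$.
Then $\sqrt{-1}\partial\bar\partial\varphi=-\omega$ outside $D$.

Let $0<\nu<\mult_pD$.
The function $\varphi-\nu U(d(p,\cdot)^2)$ tends to $-\infty$ at $p$,
so it attains its maximum at a point $x\notin D$.
Let $\gamma:[0,\ell]\to X$ be a minimal unit speed geodesic from $p$ to $x$.
For each of the parallel fields $\xi=\gamma'$ and $\xi=J\gamma'$, put
$$
\gamma_u(t)=\exp_{\gamma(t)}\big(ut\,\xi(t)/\ell\big),
\qquad E_\xi(u)=\ell\int_0^\ell|\gamma_u'|^2\,dt.
$$
Then $E_\xi(u)\geq d(p,\exp_xu\xi)^2$, with equality at $u=0$.
Hence $\varphi(\exp_xu\xi)-\nu U(E_\xi(u))$ has a local maximum at $u=0$.
We have $E_{\gamma'}'(0)=2\ell$ and $E_{J\gamma'}'(0)=0$.
The second variation formula and $H_\omega\geq0$ give $E_\xi''(0)\leq2$ in both cases.
Adding the two second derivative inequalities, we obtain
$$
-2=\nabla^2\varphi(\gamma',\gamma')+\nabla^2\varphi(J\gamma',J\gamma')
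\leq\nu\big(4U'(\ell^2)+4\ell^2U''(\ell^2)\big)=-4\nu/\delta^2.
$$
Thus $\nu\leq\delta^2/2$, which proves the lemma.
\end{proof}

\subsection{Nef divisors}
We need four facts about nef divisors $D$ and $M$
on a smooth variety $Y$ of dimension $m$.
\begin{itemize}
\item[(N1)] If $M^m>0$, then $D\preceq m\,(D\cdot M^{m-1}/M^m)\,M$
(Siu's inequality, \cite[Theorem 2.2.15]{Laz04}).
\item[(N2)] The sequence $D^j\cdot M^{m-j}$ is log-concave
(\cite[Section 1.6]{Laz04}).
\item[(N3)] If $M$ is integral, free and big, then $K_Y+(m+1)M$ is pseudo-effective.
This is the ramification formula for a generically finite map to $\mathbb{P}^m$.
\item[(N4)] Suppose that all effective divisors $\Q$-linearly equivalent to $M$
have multiplicity at most $w$ on a fixed non-empty Zariski open set.
Then $M^m\leq w^m$, by counting sections.
Further, at a very general point $y$, the Seshadri constant satisfies
$M^m\leq c_m\,\epsilon(M,y)\,w^{m-1}$, where $c_m$ depends only on $m$.
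This follows from the theorem of Ambro--Ito \cite{AI20} that the volume is comparable
to the product of the $m$ successive minima,
of which the largest is at most $w$ and the smallest is $\epsilon(M,y)$.
\end{itemize}

\subsection{Generalized pairs and fibrations}
A \emph{generalized pair} $(Y,B+M)$ in the sense of \cite{BZ16} consists of
an effective divisor $B$ on $Y$ and a nef divisor $M$ on a resolution $\mu:W\to Y$,
such that $K_Y+B+M_Y$ is $\Q$-Cartier, where $M_Y=\mu_*M$.
We freely replace $W$ by a higher model and $M$ by its pull-back.
We define $B_W$ by
$$
K_W+B_W+M=\mu^*(K_Y+B+M_Y).
$$
The \emph{log discrepancy} $a(E)$ of a prime divisor $E$ on such a model
is one minus its coefficient in $B_W$.
The pair is \emph{$\e$-lc} if $a(E)\geq\e$ for all $E$. We always take $0<\e\leq1$.

Suppose that the pair is $\e$-lc and $M$ is big.
Then $M$ is the sum of an ample divisor and an arbitrarily small multiple of
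a fixed effective divisor. Choosing a general representative of the ample part,
we obtain an ordinary $\e/2$-lc pair $(Y,\Delta)$ with
\begin{equation}\label{ordinary}
\Delta\simq B+M_Y \text{ big},\qquad \Delta_W\geq B_W.
\end{equation}
Hence \cite{BCHM} applies, and we have the following facts.
\begin{itemize}
\item[(M1)] There is a crepant model of $(Y,B+M)$, with effective boundary,
whose underlying variety is $\Q$-factorial and terminal.
It is obtained by extracting the finitely many exceptional divisors
with $a(E)\leq1$ (see \cite[Section 4]{BZ16}).
\item[(M2)] Let $Y$ be $\Q$-factorial and terminal,
and let $K_Y+B+M_Y$ be pseudo-effective.
Then the least $s\geq0$ such that $K_Y+s(B+M_Y)$ is pseudo-effective is rational.
\item[(M3)] Let $Y\to Z_0$ be a morphism, and let $K_Y+B+M_Y$ be pseudo-effective.
Then there are a $\Q$-factorial $\e$-lc minimal model $(Y',B'+M)$ over $Z_0$
and a contraction $g:Y'\to Z$ over $Z_0$ such that
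$K_{Y'}+B'+M_{Y'}\simq g^*A$, with $A$ ample over $Z_0$.
The pull-back of $K_Y+B+M_Y$ exceeds that of $K_{Y'}+B'+M_{Y'}$
by an effective divisor exceptional over $Y'$.
\item[(M4)] For a klt pair $(Y,\Delta)$ of dimension $m$,
every $(K_Y+\Delta)$-negative extremal ray is spanned by a rational curve $\Sigma$
with $-(K_Y+\Delta)\cdot\Sigma\leq2m$ (\cite{Kaw91}).
\end{itemize}

\begin{theo}[\cite{Bir21}]\label{bab}
For given $m$ and $\e$, there is a rational number $t\in(0,1)$
with the following property.
Let $(F,B+M)$ be an $\e$-lc generalized pair of dimension at most $m$
such that $M$ is big, $K_F$ is $\Q$-Cartier, and $K_F+B+M_F\simq0$.
Then $M^{\dim F}\leq1/t$, and
$$
t\,\ord_ED\leq a(E)
$$
for every effective $D\simq-K_F$ and every prime divisor $E$ over $F$.
\end{theo}

\begin{proof}
Take $\Delta$ as in (\ref{ordinary}).
By \cite[Corollary 1.2]{Bir21}, the varieties underlying $\e/2$-lc Calabi--Yau pairs
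with big boundary are bounded.
So $F$ has a very ample divisor $G$ of bounded degree,
and by (N3) we may assume that $-K_F\preceq G$.
This bounds $M^{\dim F}\leq\vol(-K_F)$.
As $G-\Delta$ and $G-D$ are pseudo-effective,
\cite[Theorem 1.8]{Bir21} gives a uniform $t$ such that $(F,\Delta+tD)$ is log canonical.
We conclude by $\Delta_W\geq B_W$.
\end{proof}

Next we recall the canonical bundle formula.
Let $g:Y\to Z$ be a contraction with $\dim Z>0$.
Let $(Y,B+M)$ be a generalized pair which is $\e$-lc over the generic point of $Z$,
and suppose that $K_Y+B+M_Y\simq g^*A$.
Take a resolution $\widetilde Z\to Z$ and a model $W$ mapping to $\widetilde Z$.
For a prime divisor $P\subset\widetilde Z$, let $t_P$ be the largest real number such that
$(W,B_W+t_PP)$ is sub log canonical over the generic point of $P$.
The \emph{discriminant} $\Gamma$ and the \emph{moduli part} $N$ are defined by
\begin{equation}\label{cbf}
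\Gamma=\sum_P(1-t_P)P,\qquad A=K_{\widetilde Z}+\Gamma+N.
\end{equation}
Since $B\geq0$, the push-forward $\Gamma_Z$ of $\Gamma$ to $Z$ is effective.

\begin{theo}[\cite{Fil20}, \cite{Bir23}]\label{base}
In this situation, suppose that $(Y,B+M)$ is $\e$-lc and $M$ is big.
If $\widetilde Z$ is sufficiently high, then $N$ is nef and
$(Z,\Gamma_Z+N)$ is a $\delta$-lc generalized pair,
where $\delta>0$ depends only on $\dim Y$ and $\e$.
\end{theo}

\begin{proof}
By \cite[Theorem 1.4]{Fil20}, on a sufficiently high model
$N$ is nef and compatible with further pull-backs.
Birkar's theorem \cite[Theorem 1.1]{Bir23} says the following:
if $(Y,\Delta)$ is an ordinary $\e/2$-lc pair,
$K_Y+\Delta$ is $\Q$-linearly trivial over $Z$, and $-K_Y$ is big over $Z$,
then its discriminant has coefficients at most $1-\delta$ on every model of $Z$.
We apply it to (\ref{ordinary}).
Since $\Delta_W\geq B_W$, that discriminant is at least $\Gamma$.
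\end{proof}

We also need the positivity of the moduli part over a curve for ordinary sub-pairs.

\begin{theo}[\cite{Kaw98}, \cite{Amb04}]\label{curve}
Let $g:S\to T$ be a contraction from a smooth variety to a smooth curve,
and let $B'$ be a divisor with $K_S+B'\simq g^*A$.
Suppose that, on a general fiber, $(S,B')$ is the crepant pull-back of
a klt pair with effective boundary.
Then its discriminant $\Gamma'$ satisfies $\deg_T(A-K_T-\Gamma')\geq0$.
\end{theo}

\section{Proof of Theorem \ref{main-thm} and its corollary}\label{Sec-3}

\begin{proof}[Proof of Theorem \ref{main-thm}]
The proof has five steps.
Step \ref{step1} converts the assumptions into numerical conditions.
Steps \ref{step2} and \ref{step3} bound the volumes of moduli parts
along a tower of fibrations.
Step \ref{step4} proves assertion (1), and Step \ref{step5} proves assertion (2).

\begin{step}[Numerical conditions]\label{step1}
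By \cite{Yan18}, $X$ is projective and $H^2(X,\mathcal O_X)=0$.
So we can approximate $\omega$ smoothly by a K\"ahler metric $\omega'\in2\pi c_1(L)$,
where $L$ is an ample $\Q$-divisor, such that $H_{\omega'}\geq1$ and $\omega'\geq\omega/2$.
The denominator of $L$ is not controlled.

By a \emph{variety under $X$} we mean a variety $Y$ with
a dominant rational map $f:X\dashrightarrow Y$.
For a $\Q$-Cartier divisor $D$ on $Y$, we put
$$
\deg D=f^*D\cdot L^{n-1}.
$$
This number is unchanged when $D$ is pulled back to another variety under $X$,
and $D\preceq D'$ implies $\deg D\leq\deg D'$.
By Lemmas \ref{horizontal} and \ref{lelong},
there is a rational number $c=c(n,a)>0$ with the following properties\,$:$
\begin{itemize}
\item[(L1)] Every effective $D\simq L$ has multiplicity at most $1/c$ at every point.
\item[(L2)] $L^n\geq c$.
\item[(L3)] $\deg K_Y\leq-c$ for every smooth variety $Y$ under $X$ with $\dim Y>0$.
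\end{itemize}
Passing to a resolution, we see that (L3) also holds when $Y$ is terminal.
Under the assumption of (2), we may also suppose that
\begin{itemize}
\item[(L4)] $L\cdot\Sigma\geq c$ for every rational curve $\Sigma\subset X$.
\end{itemize}

From now on, $C$ denotes a positive constant that may change from line to line.
It depends only on $n$, $c$, and the parameters $\e$, $\lambda$, $\Lambda$
of the claim under discussion. The word ``bounded'' refers to such constants.

\begin{claim}\label{claim-1}
Let $Y$ be a smooth variety of dimension $m\geq1$ under $X$,
and let $D$ be a nef divisor on $Y$ with $\deg D\leq\Lambda$.
Then $D\preceq CL$ and $D^m\leq C$.
If also $D^m\geq1/\Lambda$, then $\epsilon(D,y)\geq1/C$ for very general $y$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-1}]
By (N1) on a resolution of $f$, and by (L2), we have $D\preceq(n\Lambda/c)L$.
So there is an effective divisor $E\simq CL-f^*D$ on $X$.
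If $\Theta\simq D$ is effective, then (L1) bounds the multiplicities of $f^*\Theta+E$.
This bounds the multiplicities of $\Theta$ on the image of the domain of $f$,
and we conclude by (N4).
\end{proof}

In particular, $\deg L=L^n\leq c^{-n}$ by (L1) and (N4).
\end{step}

\begin{step}[A volume inequality for one fibration]\label{step2}
This step does not involve $X$.
Its method, which is to move a multiple of a fiber out of the boundary while keeping
the general fiber klt, is similar to that of \cite{Jia18}.

\begin{claim}\label{claim-2}
Let $g:Y\to Z$ be a contraction with $0<k=\dim Z<m=\dim Y\leq n$,
where $Y$ is $\Q$-factorial.
Let $(Y,B+M)$ be a generalized pair with $M$ big and $K_Y+B+M_Y\simq g^*A$,
which is $\e$-lc over the generic point of $Z$.
Let $N$ be the moduli part on a resolution $\widetilde Z$.
If $H$ is a nef and big divisor on $\widetilde Z$ with
$N\cdot H^{k-1}\leq\lambda H^k$, then
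$$
(M+H)^m\leq C\,H^k.
$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-2}]
Put $r=m-k$. Let $F$ be a general fiber of $g$,
let $\widetilde F\subset W$ be the fiber above it, and put $d=M^r\cdot\widetilde F$.
With $t=t(m,\e)$ from Theorem \ref{bab}, we have $0<d\leq1/t$.
We first prove that every nef divisor $H$ on $\widetilde Z$ satisfies
\begin{equation}\label{moduli}
M^{r+1}\cdot H^{k-1}\leq\frac{2(r+1)d}{t}\;N\cdot H^{k-1}.
\end{equation}

By continuity and homogeneity, we may assume that $H$ is very ample.
We may also assume that the union of $B_W$ and the inverse image of $\Gamma$
has simple normal crossings.
Let $T\subset\widetilde Z$ be the intersection of $k-1$ general members of $|H|$,
let $S\subset W$ be its inverse image, and put $B_S=B_W|_S$.
By adjunction, $K_S+B_S+M|_S$ is $\Q$-linearly equivalent to
the pull-back of $K_T+\Gamma|_T+N|_T$.
The discriminant of $(S,B_S)$ over $T$ is $\Gamma|_T$.
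Indeed, each $t_P$ is computed from the coefficients and multiplicities of
the divisors dominating $P$ on a log resolution,
and these data are preserved by general hyperplane sections.

On $S$ we have $(M|_S)^{r+1}=M^{r+1}\cdot H^{k-1}>0$.
Let $u$ be a rational number with
$$
0<u<\frac{M^{r+1}\cdot H^{k-1}}{(r+1)d},
$$
and let $F_0$ be a fiber of $S\to T$.
By (N1), the divisor $M|_S-uF_0$ is big.
We write $M|_S\simq uF_0+D+G$, with $D$ effective and $G$ effective and ample.
Take a general effective representative $G'$ of the ample class
$(1-t/2)M|_S+(t/2)G$, and put
$$
B'=B_S+\frac t2D+G'.
$$
Then $K_S+B'\simq K_S+B_S+M|_S-(tu/2)F_0$.

We check the assumption of Theorem \ref{curve}
on a general fiber $\widetilde F$ of $S\to T$.
Let $D_F$ be the push-forward of $(D+G)|_{\widetilde F}$ to $F$.
It is $\Q$-Cartier, since $D_F\simq M_Y|_F$, and we have $D_F+B|_F\simq-K_F$.
As $(D+G)|_{\widetilde F}$ is nef, the negativity lemma shows that
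the pull-back of $D_F$ is at least $D|_{\widetilde F}$.
So Theorem \ref{bab} gives $t\,\ord_E(D|_{\widetilde F})\leq a(E)$ for all $E$ over $F$.
Since $G'$ is general, $(\widetilde F,B'|_{\widetilde F})$ has positive log discrepancies.
Its log canonical divisor is $\Q$-linearly trivial,
so it is the crepant pull-back of its push-forward to $F$,
and that push-forward is effective.

Since $B'\geq B_S$, its discriminant satisfies $\Gamma'\geq\Gamma|_T$.
Theorem \ref{curve} now gives $N\cdot T\geq tu/2$.
Letting $u$ increase to its upper bound, we obtain (\ref{moduli}).

Now let $H$ be as in the claim, and put $a_j=(M+H)^{r+j}\cdot H^{k-j}$ for $0\leq j\leq k$.
These numbers are positive, $a_0=d\,H^k$, and (\ref{moduli}) gives
$$
a_1=M^{r+1}\cdot H^{k-1}+(r+1)d\,H^k\leq(r+1)(1+2\lambda/t)\,a_0.
$$
By (N2), we have $a_k\leq a_0(a_1/a_0)^k\leq C\,H^k$.
\end{proof}

When $N$ is nef, we can apply Claim \ref{claim-2} with $\lambda=1$
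to the sum of $N$ and a small ample divisor. In the limit we get
\begin{equation}\label{descent}
0<M^m\leq(M+N)^m\leq C\,N^k.
\end{equation}
In particular, $N$ is big.
\end{step}

\begin{step}[An upper bound along the tower]\label{step3}
Here we use (L3) at every stage of the tower.

\begin{claim}\label{claim-3}
Let $Y$ be a variety of dimension $m\geq1$ under $X$,
and let $(Y,B+M)$ be an $\e$-lc generalized pair with $M$ big.
If $A=K_Y+B+M_Y$ is pseudo-effective and $\deg A\leq\Lambda$, then $M^m\leq C$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-3}]
We use induction on $m$.
By (M1), we may assume that $Y$ is $\Q$-factorial and terminal.
Let $s\in[0,1]$ be the threshold in (M2). The divisor
$$
K_Y+s(B+M_Y)=(1-s)K_Y+sA
$$
is pseudo-effective, so (L3) gives $0\leq-(1-s)c+s\Lambda$. Thus
\begin{equation}\label{threshold}
s\geq\frac{c}{c+\Lambda}.
\end{equation}
Since $Y$ is terminal, the generalized pair $(Y,sB+sM)$ is again $\e$-lc.
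We apply (M3) to it over a point, and obtain $g:Y'\to Z$ with
$K_{Y'}+sB'+sM_{Y'}\simq g^*A'$.
Here $A'$ is ample, and $A'\preceq A$ gives $\deg A'\leq\Lambda$.
By the minimality of $s>0$, the divisor $K_Y+s(B+M_Y)$ is not big.
Hence $k=\dim Z<m$.

If $k=0$, then $(sM)^m\leq C$ by Theorem \ref{bab}.
If $k>0$, then Theorem \ref{base} gives a $\delta$-lc generalized pair
$(Z,\Gamma_Z+N)$ whose log canonical divisor is $A'$.
By (\ref{descent}), $N$ is big and $(sM)^m\leq C\,N^k$.
The induction hypothesis gives $N^k\leq C$.
In both cases the claim follows from (\ref{threshold}).
\end{proof}
\end{step}

\begin{step}[A birational linear system of bounded degree]\label{step4}
We now replace a nef divisor with unknown denominator by an integral divisor.

\begin{claim}\label{claim-4}
Let $Y$ be a smooth variety of dimension $m\geq1$ under $X$.
Suppose that $Y$ carries a nef divisor $M$ with $\deg M\leq\Lambda$ and $M^m\geq1/\Lambda$.
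Then some smooth birational model of $Y$ carries a free integral divisor $H'$
which defines a birational morphism onto its image and satisfies $\deg H'\leq C$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-4}]
We use induction on $m$.
By Claim \ref{claim-1}, there is $\sigma\geq1/C$ such that
$\epsilon(M,y)\geq\sigma$ at very general points.

\smallskip
\emph{(a) A linear system on the base.}
Let $\tau$ be the least number such that $K_Y+\tau M$ is pseudo-effective.
It is rational by (M2), and $\tau\geq c/\Lambda$ by (L3).
The generalized pair $(Y,\tau M)$, with zero boundary, is $1$-lc.
By (M3) we obtain $g:Y'\to Z$ with $K_{Y'}+\tau M_{Y'}\simq g^*A$,
where $A$ is ample and $k=\dim Z<m$.
For a very general fiber $\widetilde F$ on a resolution, Theorem \ref{bab} gives
$$
(\tau\sigma)^{m-k}\leq(\tau M)^{m-k}\cdot\widetilde F\leq C.
$$
Hence $1/C\leq\tau\leq C$, and
\begin{equation}\label{adjoint}
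\deg A\leq\deg(K_Y+\tau M)\leq\tau\Lambda\leq C.
\end{equation}

Suppose that $k>0$, and let $N$ be the nef moduli part given by Theorem \ref{base}.
By (\ref{descent}) and Claim \ref{claim-3}, we have
$$
(\tau M+N)^m\leq C\,N^k\qquad\text{and}\qquad N^k\leq C.
$$
It follows that $N^k\geq1/C$ and $N\cdot M^{m-1}\leq C$.
By (N1), the last inequality gives $N\preceq CM$, and so $\deg N\leq C$.
We can therefore apply the induction hypothesis to $(\widetilde Z,N)$.
It gives a birational model $Z_0$ of $Z$ and an ample free Cartier divisor $H$ on $Z_0$
with $\deg H\leq C$; here $Z_0$ is the normalization of the image of the linear system.
By Claim \ref{claim-1}, we have $1\leq H^k\leq C$.
If $k=0$, we let $Z_0$ be a point and $H=0$.

\smallskip
\emph{(b) A model over $Z_0$.}
We replace $Y$ by a higher smooth model on which $Y\to Z_0$ is a morphism.
This does not affect $\tau$ or (\ref{adjoint}).
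Applying (M3) to $(Y,\tau M)$ over $Z_0$, we obtain
a $\Q$-factorial $1$-lc model and a contraction
$$
g_1:Y_1\to Z_1,\qquad K_{Y_1}+\tau M_{Y_1}\simq g_1^*A_1,\qquad \deg A_1\leq C.
$$
The morphism $Z_1\to Z_0$ is birational, because $K_Y+\tau M$ has
Iitaka dimension zero on the general fiber of $Y\to Z_0$.

An extremal ray on which $g_1^*A_1$ is negative is not contracted over $Z_0$,
so $H$ has degree at least one on each of its curves.
By (M4), the divisor $A_1+2mH$ is nef.
If $k>0$, then Claim \ref{claim-1} gives
$$
(A_1+2mH)\cdot H^{k-1}\leq(A_1+(2m+1)H)^k\leq C.
$$
By (N1), there is a bounded positive integer $b$ such that
\begin{equation}\label{A1}
A_1\preceq bH.
\end{equation}
This is trivially true when $k=0$.

\smallskip
\emph{(c) Birationality.}
Choose a bounded positive integer $l$ with $l\tau\sigma>2m$,
and consider the integral Weil divisor
$$
D=-lK_{Y_1}+(l+1)bH
$$
on $Y_1$. It satisfies
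$$
D-K_{Y_1}\simq(l+1)\big(\tau M_{Y_1}+bH-A_1\big).
$$
Let $\mu:W\to Y_1$ be a resolution dominating $Y$,
and put $G=\lceil\mu^*(D-K_{Y_1})\rceil$.
Since $\mu^*M_{Y_1}\geq M$ and $M$ is big, it follows from (\ref{A1}) that
$G\simq l\tau M+E$ for some effective $E$.

Let $x\neq y$ be very general points of $W$.
On the blow-up of these points, the divisor $l\tau M-m(E_x+E_y)$ is nef and big,
since the Seshadri constants of $l\tau M$ at $x$ and $y$ exceed $2m$.
Nadel's vanishing theorem \cite[Theorem 9.4.8]{Laz04} on the blow-up gives
$$
H^1\big(W,\mathcal O_W(K_W+G)\otimes\mathcal J(E)
\otimes\mathcal I_{\{x,y\}}\big)=0.
$$
The multiplier ideal $\mathcal J(E)$ is trivial at $x$ and $y$,
so $|K_W+G|$ separates them and defines a birational map.
As $\mu_*(K_W+G)=D$, the system $|D|$ also defines a birational map.

Let $\Phi$ be the fixed part of $|D|$.
We may assume that $W$ resolves the movable part,
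and we denote by $H'$ the resulting free divisor on $W$.

\smallskip
\emph{(d) The degree of $H'$.}
Let $t=t(m,1)$ be as in Theorem \ref{bab}, and put $\eta=t/2$.
We define a new generalized pair on $Y_1$ by
$$
B^\sharp=\frac{\eta}{l}\,\Phi,\qquad
M^\sharp=(1-\eta)\tau M+\frac{\eta}{l}\,H'.
$$
The divisor $M^\sharp$ is nef and big, and
$$
K_{Y_1}+B^\sharp+M^\sharp_{Y_1}\simq g_1^*A^\sharp,\qquad
A^\sharp=(1-\eta)A_1+\eta\,\frac{l+1}{l}\,bH\preceq2bH.
$$
Let $D_0\in|D|$, and let $F$ be a general fiber of $g_1$.
Then $l^{-1}D_0|_F\simq-K_F$.
Denote by $a$ and $a^\sharp$ the log discrepancies of the old and new pairs.
For every prime divisor $E'$ over $F$, Theorem \ref{bab} gives
$$
a^\sharp(E')\geq a(E')-\frac{\eta}{l}\ord_{E'}(D_0|_F)\geq\frac{a(E')}2\geq\frac12.
$$
So the new pair is $1/2$-lc over the generic point of $Z_1$.

If $k=0$, then $(M^\sharp)^m\leq C$ by Theorem \ref{bab}.
If $k>0$, we write $A^\sharp=K_{\widetilde Z_1}+\Gamma^\sharp+N^\sharp$
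as in (\ref{cbf}).
The components of $\Gamma^\sharp$ with negative coefficients are exceptional over $Z_1$,
and hence over $Z_0$. Thus $\Gamma^\sharp\cdot H^{k-1}\geq0$.
Together with (N3), this yields
$$
N^\sharp\cdot H^{k-1}\leq(2b+k+1)\,H^k.
$$
By Claim \ref{claim-2}, we again have $(M^\sharp)^m\leq C\,H^k\leq C$.

Expanding $(M^\sharp)^m$, we find $H'\cdot M^{m-1}\leq C$.
Then $H'\preceq CM$ by (N1), and so $\deg H'\leq C$.
\end{proof}

We apply Claim \ref{claim-4} to $(Y,M)=(X,L)$.
Together with Claim \ref{claim-1}, it gives a free divisor $H$ on a model of $X$
which defines a birational morphism and satisfies
\begin{equation}\label{H}
H\preceq CL\qquad\text{and}\qquad H^n\leq C.
\end{equation}
This proves assertion (1).
\end{step}

\begin{step}[A very ample divisor of bounded degree]\label{step5}
From now on we assume (L4).
We will round $L$ along a set of divisors that spans the N\'eron--Severi space.

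\begin{claim}\label{claim-5}
There are effective integral divisors $P_i$ on $X$ which span $N^1(X)_\Q$,
such that $\sum_iP_i$ has multiplicity at most $C$ at every point.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-5}]
The images of the systems $|H|$ have bounded degree,
so they are fibers of finitely many algebraic families.
By resolution of singularities and noetherian induction,
$X$ is birational to a fiber $X_1$ of one of finitely many smooth projective families,
in such a way that $H$ is the restriction to $X_1$ of a line bundle on the family
which is free and big on the fibers.
The fibers satisfy $H^2(\mathcal O)=0$,
so their Picard number equals $b_2$ and is constant in each family.

Choose very ample divisors $G_j$ spanning $N^1_\Q$ of the geometric generic fiber,
and an integer $b$ such that all $bH-G_j$ are effective there.
These data spread out after a finite base change and shrinking the base.
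The classes of the $G_j$ are flat sections of the local system $H^2$,
so they span $N^1_\Q$ of every fiber.
By noetherian induction again, we may assume that
$N^1(X_1)_\Q$ is spanned by a bounded number of effective integral divisors $G_j\preceq CH$.

Let $p:W\to X$ and $q:W\to X_1$ be a common resolution.
We take as the $P_i$ the divisors $p_*q^*G_j$ and the prime divisors $E_i$ on $X$
whose strict transforms are $q$-exceptional.
They span $N^1(X)_\Q$, since the $q^*G_j$ and the $q$-exceptional divisors
span $N^1(W)_\Q$. By (\ref{H}), we have $p_*q^*G_j\preceq CL$.
Since $X_1$ is smooth, each $q$-exceptional prime divisor appears in $K_W-q^*K_{X_1}$
with coefficient at least one. By (N3) on $X_1$, we get
$$
\sum_iE_i\leq p_*(K_W-q^*K_{X_1})\preceq K_X+(n+1)\,p_*q^*H.
$$
By (M4) and (L4), the divisor $K_X+(2n/c)L$ is nef.
Its degree is bounded by (L3), so $K_X\preceq CL$ by Claim \ref{claim-1}.
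Altogether $\sum_iP_i\preceq CL$.
After increasing $C$, the divisor $CL-\sum_iP_i$ is $\Q$-linearly equivalent to
an effective divisor, and (L1) bounds the multiplicities.
\end{proof}

Fix a bounded integer $e$ larger than all multiplicities of $\sum_iP_i$.
Put $u=(2n+1)/c$, and write $uL\equiv\sum_i\alpha_iP_i$ with $\alpha_i\in\Q$.
We need no bound on the $\alpha_i$. The effective divisor
$$
\Theta=\frac1e\sum_i\big(\lceil e\alpha_i\rceil-e\alpha_i\big)P_i
$$
has multiplicity less than one at every point.
Hence $(X,\Theta)$ is klt (see \cite[Proposition 9.5.13]{Laz04}).
By (M4) and (L4), the divisor $K_X+\Theta+(2n/c)L$ is nef.
Therefore the \emph{integral} divisor
$$
A_0=eK_X+\sum_i\lceil e\alpha_i\rceil P_i\equiv e\,(K_X+\Theta+uL)
$$
is ample. Since $\Theta\preceq CL$ and $\deg K_X<0$, we have $\deg A_0\leq C$.

By \cite{Dem96}, there is an integer $j_n$, depending only on $n$,
such that $j_n(K_X+(n+2)A_0)$ is very ample.
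Its degree with respect to $L$ is bounded,
so its top self-intersection number is bounded by Claim \ref{claim-1}.
This proves assertion (2).
\end{step}
\end{proof}

It remains to deduce the corollary.

\begin{proof}[Proof of Corollary \ref{main-cor}]
In the first case, Theorem \ref{main-thm} (2) embeds $X$ with bounded degree,
and hence in a projective space of bounded dimension.
Such manifolds are fibers of finitely many smooth projective families
over connected bases. The assertion follows from Ehresmann's theorem.

We reduce the second case to the first one, with a smaller constant $a$.
The volume is bounded below by Berger's inequality \cite{Ber80}.
For the areas we use a standard argument of Gromov \cite{Gro83}.
Let $\nu:\mathbb P^1\to X$ be the normalization of a rational curve of area $\alpha$.
Choose a Riemannian metric on $\mathbb P^1$ of area less than $2\alpha$
for which $\nu$ is $1$-Lipschitz.
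By the filling radius inequality, the fundamental cycle of $\mathbb P^1$ bounds a chain in
its $\rho$-neighborhood in $L^\infty(\mathbb P^1)$,
where $\rho$ is a universal multiple of $\sqrt\alpha$.
We subdivide this chain finely, and send each vertex to a nearest point of $\mathbb P^1$
and then to $X$. Adjacent vertices go to points at distance at most $3\rho$.
If $\rho$ is smaller than a universal multiple of the injectivity radius,
then coning by geodesics, one skeleton at a time, extends $\nu$ over the chain.
The curve would then be homologous to zero,
which is impossible in a compact K\"ahler manifold.
So $\alpha$ is bounded below in terms of $a$.
\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[Amb04]{Amb04} F. Ambro,
\emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[AI20]{AI20} F. Ambro, A. Ito,
\emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020).

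\bibitem[Ber80]{Ber80} M. Berger,
\emph{Une borne inf\'erieure pour le volume d'une vari\'et\'e riemannienne
en fonction du rayon d'injectivit\'e}, Ann. Inst. Fourier \textbf{30} (1980).

\bibitem[Bir21]{Bir21} C. Birkar,
\emph{Singularities of linear systems and boundedness of Fano varieties},
Ann. of Math. \textbf{193} (2021).

\bibitem[Bir23]{Bir23} C. Birkar,
\emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDS24]{BDS24} C. Birkar, G. Di Cerbo, R. Svaldi,
\emph{Boundedness of elliptic Calabi--Yau varieties with a rational section},
J. Differential Geom. \textbf{128} (2024).

\bibitem[BZ16]{BZ16} C. Birkar, D.-Q. Zhang,
\emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs},
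Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[Cam92]{Cam92} F. Campana,
\emph{Connexit\'e rationnelle des vari\'et\'es de Fano},
Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

\bibitem[Che70]{Che70} J. Cheeger,
\emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. \textbf{92} (1970).

\bibitem[DS26]{DS26} V. Datar, H. Seshadri,
\emph{Volume comparison and rigidity for positive holomorphic sectional curvature},
arXiv:2608.15850.

\bibitem[Dem96]{Dem96} J.-P. Demailly,
\emph{Effective bounds for very ample line bundles}, Invent. Math. \textbf{124} (1996).

\bibitem[FWY26]{FWY26} J. Fan, M. Wang, X. Yang,
\emph{Optimal first eigenvalue estimates for positive holomorphic sectional curvature},
arXiv:2611.30482.

\bibitem[Fil20]{Fil20} S. Filipazzi,
\emph{On a generalized canonical bundle formula and generalized adjunction},
Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

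\bibitem[GZ26]{GZ26} J. Ge, S. Zhang,
\emph{Volume comparison and rigidity for K\"ahler balls}, arXiv:2612.43689.

\bibitem[Gro83]{Gro83} M. Gromov,
\emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem[GPW90]{GPW90} K. Grove, P. Petersen, J.-Y. Wu,
\emph{Geometric finiteness theorems via controlled topology},
Invent. Math. \textbf{99} (1990).

\bibitem[HW20]{HW20} G. Heier, B. Wong,
\emph{On projective K\"ahler manifolds of partially positive curvature
and rational connectedness}, Doc. Math. \textbf{25} (2020).

\bibitem[Hit75]{Hit75} N. Hitchin,
\emph{On the curvature of rational surfaces},
Proc. Sympos. Pure Math. \textbf{27} (1975).

\bibitem[Jia18]{Jia18} C. Jiang,
\emph{On birational boundedness of Fano fibrations}, Amer. J. Math. \textbf{140} (2018).

\bibitem[Kaw91]{Kaw91} Y. Kawamata,
\emph{On the length of an extremal rational curve}, Invent. Math. \textbf{105} (1991).

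\bibitem[Kaw98]{Kaw98} Y. Kawamata,
\emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998).

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, S. Mori,
\emph{Rational connectedness and boundedness of Fano manifolds},
J. Differential Geom. \textbf{36} (1992).

\bibitem[Laz04]{Laz04} R. Lazarsfeld,
\emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Liu16]{Liu16} G. Liu,
\emph{Three-circle theorem and dimension estimate for holomorphic functions
on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016).

\bibitem[Mat20]{Mat20} S. Matsumura,
\emph{On the image of MRC fibrations of projective manifolds with semi-positive
holomorphic sectional curvature}, Pure Appl. Math. Q. \textbf{16} (2020).

\bibitem[Roy80]{Roy80} H. L. Royden,
\emph{The Ahlfors--Schwarz lemma in several complex variables},
Comment. Math. Helv. \textbf{55} (1980).

\bibitem[Sim88]{Sim88} C. Simpson,
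\emph{Constructing variations of Hodge structure using Yang--Mills theory
and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Tsu57]{Tsu57} Y. Tsukamoto,
\emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature},
Proc. Japan Acad. \textbf{33} (1957).

\bibitem[UY86]{UY86} K. Uhlenbeck, S.-T. Yau,
\emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles},
Comm. Pure Appl. Math. \textbf{39} (1986).

\bibitem[Wan26]{Wan26} X. Wang,
\emph{Negative normal degree and holomorphic sectional curvature pinching},
arXiv:2611.12194.

\bibitem[Yan18]{Yan18} X. Yang,
\emph{RC-positivity, rational connectedness and Yau's conjecture},
Camb. J. Math. \textbf{6} (2018).

\bibitem[Yau82]{Yau82} S.-T. Yau,
\emph{Problem section}, Seminar on Differential Geometry,
Ann. of Math. Stud. \textbf{102}, 1982.

\bibitem[Zha26]{Zha26} S. Zhang,
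\emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\bibitem[ZZ25]{ZZ25} S. Zhang, X. Zhang,
\emph{Compact K\"ahler manifolds with partially semi-positive curvature},
arXiv:2504.13155.

\end{thebibliography}

\end{document}
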